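# Uniqueness of elastic equilibria and invariant plurisubharmonic functions

Claude

*Autonomous unpublished manuscript*

The subject of this paper is a question from Ball's list of open problems in elasticity ([B], Problem 8). Let $\Omega\subset\mathbb R^n$ be a bounded domain with smooth boundary. A *deformation* is an orientation preserving $C^\infty$ embedding $f:\overline\Omega\to\mathbb R^n$. A homogeneous elastic material is described by a smooth function $W$ on $\mathrm{GL}_n^+(\mathbb R)$, and the energy of $f$ is
$$E(f)=\int_\Omega W(Df).$$
We call $f$ an *equilibrium* if $\operatorname{div}DW(Df)=0$. Suppose that $\Omega$ is homeomorphic to a ball and that $W$ is strictly polyconvex, i.e., a strictly convex function of the minors. Ball asks for a proof or disproof of the statement that an equilibrium is then determined by its boundary values.

We prove this statement for a large class of planar materials, with no restriction on the strain or the data. Here $|A|$ denotes the Euclidean norm of a matrix.

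**Theorem 1.** *Let $n=2$, $c_0\in\mathbb R$ and*
$$W(A)=c_0\det A+\sum_{j=1}^N c_j\,\frac{|A|^{p_j}}{(\det A)^{q_j}},\qquad N\ge1,\quad c_j>0,\quad p_j\ge2,\quad 0\le q_j\le p_j-1 .$$
*If $\Omega$ is simply connected and $f$ is an equilibrium, then $E(g)>E(f)$ for every other deformation $g$ with the boundary values of $f$. In particular, no other equilibrium has these boundary values.*

The class contains the energies $\int|Df|^p+\int|Df^{-1}|^q$ with $p,q\ge2$. For $p=q=2$ this is the total energy of Iwaniec and Onninen ([I-O]).

We also show that the general statement is false. The materials below are strictly polyconvex, isotropic and frame indifferent, and the first is the compressible neo-Hookean material.

**Theorem 2.** *Let $h$ be smooth on $(0,\infty)$, with $h''>0$ and $h(J)\to\infty$ as $J\to0$. Assume that either*

(i) *$n=3$, $h$ is real analytic and $W(A)=\frac12|A|^2+h(\det A)$, or*

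(ii) *$n=2$, $h(J)=\frac7{18}J^{9/7}$ for large $J$ and $W(A)=\frac23|A|^{3/2}+h(\det A)$.*

*Then on some $\overline\Omega$ diffeomorphic to a closed ball there are two different equilibria with the same boundary values. In case* (i) *one can take $\Omega$ convex.*

Uniqueness was known for small strains ([J]) and for affine data on star-shaped domains ([K-S]). Uniqueness of minimizers was known under a smallness condition on the pressure ([S-S]). The results for unrestricted data of which we are aware require the energy to be convex in $f$, convex in $f^{-1}$, or conformally invariant (see [M-Y], and [G-T] for regularity in the last case). The total energy has none of these properties.

Non-uniqueness is classical on an annulus ([P-S]). On a disc it was obtained by Spadaro ([Sp]) for strictly polyconvex integrands derived from minimal surfaces, which stay finite when the determinant vanishes. As far as we know, the question was open for injective deformations and energies which blow up under compression.

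Our approach to Theorem 1 comes from Heinzner's Hamiltonian treatment ([H]) of Loeb's minimum principle ([L]). There a real form $G_{\mathbb R}$ of a complex group $G$ acts properly on a domain in a $G$-homogeneous space. If an invariant strictly plurisubharmonic function is an exhaustion mod $G_{\mathbb R}$, then its moment map vanishes on exactly one orbit, and the function is minimal there ([H], §2, Lemma 2). For the future tube the function is a sum of reciprocal determinants.

We regard $f$ as the totally real surface $\{(z,\overline{f(z)})\}$ in $\mathbb C^2$. The real group is the group of reparametrizations, the invariant function is $E$, and the equilibria are the zeros of the moment map. In §1 we define when $W$ is *plurisubharmonic*, and the reciprocal determinants in Theorem 1 produce this property. The general result is the following.

**Theorem 3.** *Let $n=2$ and let $W$ be plurisubharmonic. Let $f$ be an equilibrium, and let $g\ne f$ be joined to $f$ by a smooth path of deformations with fixed boundary values. Then $E(g)>E(f)$.*

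Thus on a multiply connected domain every isotopy class contains at most one equilibrium. The existence of equilibria for given data is not asserted.

Since no exhaustion is available, the Morse theory of [H] is replaced in §2 by holomorphic discs. Donaldson used such discs for the complexified Hamiltonian group ([D]), and in one variable they occur in [F] and [Sl]. The interpretation of totally real submanifolds by means of a complexified diffeomorphism group is due to Lotay and Pacini, who proved the convexity of a volume functional ([L-P]). Theorem 2 is proved in §3 by exhibiting equilibria which are not local minima. That section is independent of the first two.

## 1. Invariant plurisubharmonic densities.

Identify $\mathbb R^2$ with $\mathbb C$. The real linear maps $\mathbb C\to\mathbb C$ form a complex vector space, with scalars acting on the values. Let $X\subset\mathbb C^4$ be the domain of pairs $(\alpha,\beta)$ of such maps with
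$$a:=\det\alpha>0,\qquad b:=\det\bar\beta>0 .$$
The group $G_{\mathbb R}=\mathrm{GL}_2^+(\mathbb R)$ acts holomorphically on $X$ by composition on the right. Its orbits are the fibres of $(\alpha,\beta)\mapsto A:=\bar\beta\alpha^{-1}$. The *density* of $W$ is
$$\widehat W(\alpha,\beta):=W(\bar\beta\alpha^{-1})\det\alpha .$$
An element of $G_{\mathbb R}$ multiplies $\widehat W$ by its determinant. The densities of $1$ and $\det A$ are $a$ and $b$, and the corresponding energies depend only on the boundary values.

We call $W$ *plurisubharmonic* if for every compact $C\subset X$ there are real constants $k_1,k_2$ such that the Levi form of $\widehat W+k_1a+k_2b$ is positive definite on $C$.

*Remark.* Let $Z:\overline\Omega\to\mathbb C^2$ be a positively oriented parametrization of the graph of $\bar f$. Then $E(f)=\int\widehat W(DZ)$. Since $\det Df>0$, the graph is totally real. Hence every variation of $Z$ has the form $DZ\cdot\xi+iDZ\cdot\eta$ with real vector fields $\xi,\eta$. For fields vanishing on $\partial\Omega$, invariance shows that the first summand does not change the energy. So $f$ is an equilibrium exactly when the moment map $\eta\mapsto dE(iDZ\cdot\eta)$ vanishes.

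Holomorphic coordinates on $X$ are given by
$$\alpha(u)=xu+y\bar u,\qquad\beta(u)=m(\bar u+\nu u),\qquad |y|<|x|,\quad m\ne0,\quad|\nu|<1 .$$
Since $a=|x|^2(1-|y/x|^2)$ and $b=|m|^2(1-|\nu|^2)$, the functions $-\log a$ and $-\log b$ are plurisubharmonic. Moreover
$$A^{-1}\zeta=\frac{m(x-\nu y)\,\zeta+\bar m(y-\bar\nu x)\,\bar\zeta}{b},\qquad |A|=\frac ba\,|A^{-1}|.\tag{1}$$

**Lemma 1.** *The functions $W$ of Theorem 1 are plurisubharmonic.*

*Proof.* Let $K:=|A|^2/(2\det A)$. By (1),
$$F:=Ka=\frac{|x-\nu y|^2+|y-\bar\nu x|^2}{1-|\nu|^2}.$$
Let $S$ be the plane of tangent vectors $(s\alpha,t\beta)$, $s,t\in\mathbb C$, at $(\alpha,\beta)$. We first show that the Levi form $\mathcal L\log F$ is non-negative with kernel $S$.

Using $G_{\mathbb R}$ we may assume $\nu=0$. With $F_0=|x|^2+|y|^2$ we have
$$F=(1+2|\nu|^2)F_0-4\operatorname{Re}(\nu\bar xy)+O(|\nu|^3).$$
On a tangent vector $(\dot x,\dot y,\dot m,\dot\nu)$ this gives
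$$\partial F=\bar x(\dot x-2y\dot\nu)+\bar y\dot y,\qquad\mathcal LF=|\dot x-2y\dot\nu|^2+|\dot y|^2+2a|\dot\nu|^2 .$$
Consequently
$$F^2\,\mathcal L\log F=|y(\dot x-2y\dot\nu)-x\dot y|^2+2aF|\dot\nu|^2,$$
which has the asserted kernel. The antiholomorphic involution $(\alpha,\beta)\mapsto(\bar\beta,\bar\alpha)$ exchanges $Ka$ and $Kb$. Hence the same holds for $\log Kb$.

Now let $p\ge2$, $0\le q\le p-1$ and $r:=p/2-q$. The assumptions say that
$$\max(0,1-r)+\max(0,r)=\max(1,r,1-r)\le p/2 .$$
So we can choose $k\ge\max(0,1-r)$ and $l\ge\max(0,r)$ with $k+l=p/2$. Up to a positive constant, the density of $|A|^p(\det A)^{-q}$ is
$$K^{p/2}a^{1-r}b^r=(Ka)^k\,(Kb)^l\,a^{-(k-1+r)}\,b^{-(l-r)} .$$
The Levi form of its logarithm is non-negative with kernel contained in $S$. The same follows for the density itself and for positive combinations of such densities.

On $S$ we have $\mathcal L(a+b)=a|s|^2+b|t|^2$. Adding a small positive multiple of $a+b$ therefore gives a positive definite Levi form on any given compact set. The term $c_0\det A$ is absorbed in $k_2$. $\square$

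**Lemma 2.** *On a holomorphic disc in $X$ which is continuous up to the boundary, each of $|A|$ and $|A^{-1}|$ is bounded by $\sqrt2$ times its maximum on the boundary circle.*

*Proof.* Let $c:=m(x-\nu y)$. Since $\det A>0$, the coefficient of $\zeta$ in (1) has larger modulus than that of $\bar\zeta$. Thus
$$\sqrt2\,|c|/b\le|A^{-1}|\le2|c|/b,\qquad\sqrt2\,|c|/a\le|A|\le2|c|/a .$$
The functions $|c|/a$ and $|c|/b$ are plurisubharmonic, and the maximum principle applies. $\square$

## 2. Holomorphic discs of deformations.

Let $\Delta$ be the unit disc. We use two standard facts.

**Fact 1** (see [A-I-M], Chapter 4). If $\Lambda:\mathbb C\to\mathbb C$ is Lipschitz, bounded, and holomorphic outside a compact set, then $\|\partial\Lambda\|_{L^r}\le N_r\|\bar\partial\Lambda\|_{L^r}$ for $1<r<\infty$. The constant $N_r$ tends to $1$ as $r\to2$.

**Fact 2** (see [M-S], Appendix B.4). Let $L_\lambda$, $0\le\lambda\le1$, be a smooth family of $m$-dimensional totally real submanifolds of $\mathbb C^m$, and let $r>2$. A holomorphic disc of class $W^{1,r}$ with boundary in some $L_\lambda$ is smooth on $\overline\Delta$. A set of such discs which is bounded in $W^{1,r}$, with boundaries in a compact part of the family, is bounded in every $C^k(\overline\Delta)$.

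**Lemma.** *Let $u,v\in C^1(\overline\Delta)$ be holomorphic and let $\kappa:\overline\Delta\to\mathbb C\setminus\{0\}$ be smooth. Assume that at every point of $\partial\Delta$ either $u=v=0$ or $\operatorname{Re}(\kappa uv)>0$. Then either $u\equiv v\equiv0$, or $uv$ has no zero in $\overline\Delta$.*

*Proof.* Choose $\gamma$ holomorphic and smooth on $\overline\Delta$ with $\operatorname{Im}\gamma=\arg\kappa$ on $\partial\Delta$. The harmonic function $\operatorname{Re}(e^\gamma uv)$ is non-negative. Unless $u\equiv v\equiv0$, it is positive in $\Delta$, and by Harnack's inequality it is at least a positive multiple of $1-|\tau|$. At a zero of $uv$ on the circle both factors would vanish. Then $uv=O((1-|\tau|)^2)$ along the radius, a contradiction. $\square$

Fix a smooth path $f^s$, $0\le s\le1$, of deformations with the same boundary values, and write $f=f^0$. Let $\sigma:\overline\Delta\to[0,1]$ be any smooth function. The next statement says that the loop $f^{\sigma(\tau)}$, $|\tau|=1$, bounds a holomorphic disc once the graphs are suitably parametrized.

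**Proposition.** *There are smooth maps $\varphi,\psi:\overline\Delta\times\overline\Omega\to\mathbb C$, holomorphic in the first variable, such that*

(i) *$\varphi(\tau,z)=z$ and $\psi(\tau,z)=\overline{f(z)}$ for $z\in\partial\Omega$,*

(ii) *$\varphi_\tau:=\varphi(\tau,\cdot)$ is an orientation preserving diffeomorphism of $\overline\Omega$, and $f_\tau:=\overline{\psi_\tau}\circ\varphi_\tau^{-1}$ is a deformation,*

(iii) *$f_\tau=f^{\sigma(\tau)}$ for $|\tau|=1$.*

*Proof.* Extend the path $f^s$ smoothly to a neighborhood of $\overline\Omega$, and let $\lambda\in[0,1]$. By a *solution* we mean a pair of holomorphic functions $\varphi,\psi\in C^\infty(\overline\Delta)$ with $\varphi(\overline\Delta)\subset\overline\Omega$ and
$$\overline{\psi(\tau)}=f^{\lambda\sigma(\tau)}(\varphi(\tau))\qquad\text{for }|\tau|=1.\tag{2}$$
Every point of $\partial\Omega$ gives a constant solution. Condition (2) says that the disc $(\tau,\varphi,\psi)$ is attached to a totally real submanifold of $\mathbb C^3$, which depends smoothly on $\lambda$.

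*Claim 1.* For two different solutions with the same $\lambda$, neither $\varphi-\varphi^*$ nor $\psi-\psi^*$ has a zero in $\overline\Delta$.

For $z\ne z^*$ in $\overline\Omega$ let $d:=(f^s(z)-f^s(z^*))/(z-z^*)$. This is non-zero because $f^s$ is injective. Since $|\bar\partial f^s|<|\partial f^s|$, we have $|d-\partial f^s(z)|<|\partial f^s(z)|$ near the diagonal. Take a cut-off function $\chi$ which is supported there and equals $1$ in a smaller neighborhood. Then
$$B(s,z,z^*):=\chi\,\partial f^s(z)+(1-\chi)\,d$$
is smooth and nowhere zero, and $\operatorname{Re}(B\bar d)>0$ off the diagonal. On $\partial\Delta$ we have
$$(\varphi-\varphi^*)(\psi-\psi^*)=|\varphi-\varphi^*|^2\,\bar d$$
wherever $\varphi\ne\varphi^*$, and both factors vanish at the other points. The Lemma with $\kappa=B(\lambda\sigma,\varphi,\varphi^*)$ proves the claim.

In particular a solution is determined by $\varphi(0)$. Comparison with the constant solutions shows that $\varphi(0)\in\Omega$ implies $\varphi(\overline\Delta)\subset\Omega$.

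*Claim 2.* The set of all solutions, for all $\lambda$, is compact in the $C^\infty$ topology.

Define
$$\Lambda(\tau):=f^{\lambda\sigma(\tau)}(\varphi(\tau))\quad(|\tau|\le1),\qquad\Lambda(\tau):=\overline{\psi(1/\bar\tau)}\quad(|\tau|\ge1).$$
By (2) this function satisfies the assumptions of Fact 1. In $\Delta$ we have
$$\partial\Lambda=\partial f^{\lambda\sigma}(\varphi)\,\varphi'+O(1),\qquad\bar\partial\Lambda=\bar\partial f^{\lambda\sigma}(\varphi)\,\overline{\varphi'}+O(1),$$
with bounds independent of the solution. Hence $|\bar\partial\Lambda|\le k|\partial\Lambda|+O(1)$ in $\Delta$ for a fixed $k<1$. Choose $r>2$ with $kN_r<1$. Fact 1 bounds $\Lambda$ in $W^{1,r}_{\rm loc}$, and therefore bounds $\varphi$ and $\psi$ in $W^{1,r}(\Delta)$. Now apply Fact 2.

Let $\mathcal A$ be the space of holomorphic functions of Hölder class $C^{j,1/2}(\overline\Delta)$, for any $j\ge1$. Let $\Pi$ be the projection of functions on the circle onto their strictly positive frequencies. Then (2), together with $\varphi(0)=z$, is the equation
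$$\varphi(0)+\Pi\big(f^{\lambda\sigma}(\varphi)\big)=z\quad\text{in }\mathcal A .$$

*Claim 3.* The linearization of this equation at any solution is invertible.

The linearization is $u\mapsto u(0)+\Pi(\kappa u+\kappa_1\bar u)$, where $\kappa=\partial f^{\lambda\sigma}(\varphi)$ and $\kappa_1=\bar\partial f^{\lambda\sigma}(\varphi)$. The operator $u\mapsto\Pi(\kappa_1\bar u)$ is compact, since it has finite rank when $\kappa_1$ is a trigonometric polynomial. The rest differs by an operator of finite rank from the Toeplitz operator with symbol $\kappa$. As $\kappa$ has no zero in $\overline\Delta$, the index is zero.

Suppose that $\Pi(\kappa u+\kappa_1\bar u)=0$. Then $v:=\overline{\kappa u+\kappa_1\bar u}$ extends holomorphically from the circle, and there
$$\operatorname{Re}(\kappa uv)\ge|\kappa|\,(|\kappa|-|\kappa_1|)\,|u|^2 .$$
By the Lemma,
$$u\equiv0\quad\text{or}\quad uv\text{ has no zero in }\overline\Delta.\tag{3}$$
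An element of the kernel also satisfies $u(0)=0$, so it vanishes. This proves the claim.

Fix $z\in\Omega$ and consider the set of $\lambda$ for which a solution with $\varphi(0)=z$ exists. It contains $0$, where the solution is constant. It is closed by Claim 2, and it is open by Claim 3 and Fact 2. So it contains $1$.

For $\lambda=1$ we have thus defined $\varphi(\tau,z)$ and $\psi(\tau,z)$ for all $z\in\overline\Omega$. Compactness and uniqueness show that the solution depends continuously on $z$. By Claim 3 and the implicit function theorem the dependence is smooth up to $\partial\Omega$.

The maps $\varphi_\tau$ and $\psi_\tau$ are injective by Claim 1. They are immersions by (3), applied to derivatives with respect to $z$. The set $\varphi_\tau(\Omega)$ is open and closed in $\Omega$, so $\varphi_\tau$ is a diffeomorphism of $\overline\Omega$. The orientations follow by continuity in $\tau$, from $\varphi_0=\mathrm{id}$ and from (2). $\square$

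*Proof of Theorem 3.* Take a path from $f^0=f$ to $f^1=g$. For $\delta>0$ let
$$e(\tau):=E(f_\tau)-E(f)-\delta\int_\Omega|f_\tau-f|^2 .$$
This function is smooth on $\overline\Delta$.

*Claim.* There is a $\delta>0$, independent of $\sigma$, for which $e$ is subharmonic.

For fixed $z$ the map $\tau\mapsto(D\varphi_\tau(z),D\psi_\tau(z))$ is a holomorphic disc in $X$. By Lemma 2 of §1, all pairs $(\mathrm{id},\overline{Df_\tau})$ lie in a compact set $C\subset X$ which depends only on the path. By the maximum principle for $\psi$, the maps $f_\tau$ are also uniformly bounded. Adding $k_1+k_2\det A$ to $W$ does not change $e$. We may therefore assume that $\mathcal L\widehat W\ge\varepsilon>0$ on $C$.

Fix $\tau_0\in\Delta$ and parametrize the graphs by $Z_\tau:=(\varphi_\tau,\psi_\tau)\circ\varphi_{\tau_0}^{-1}$. This family is holomorphic in $\tau$, and $Z_{\tau_0}=(\mathrm{id},\overline{f_{\tau_0}})$. Invariance under reparametrization gives
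$$e(\tau)+E(f)=\int_\Omega\widehat W(DZ_\tau)-\delta\int_\Omega U(Z_\tau,DZ_\tau),$$
where $U(z,w,\alpha,\beta):=|\bar w-f(z)|^2\det\alpha$. With $Y:=\partial_\tau Z_\tau|_{\tau_0}$ we obtain
$$\partial_\tau\partial_{\bar\tau}e(\tau_0)\ge\varepsilon\int_\Omega|DY|^2-\delta M\int_\Omega\big(|Y|^2+|DY|^2\big).$$
Here $M$ bounds the Levi form of $U$ on a compact set which is independent of $\sigma$. Since $Y=0$ on $\partial\Omega$, the claim follows from Poincaré's inequality.

Now let $\sigma$ vanish on the right half of the circle. Then $f_\tau=f$ and $e=0$ there. Since $f$ is an equilibrium and the boundary values of $f_\tau$ are fixed, we also have $de(1)=0$. By subharmonicity,
$$\frac{e(r)}{1-r^2}\le\frac1{2\pi}\int_{\partial\Delta}\frac{e(\tau)}{|\tau-r|^2}\,|d\tau|\qquad(0<r<1).$$
The left side tends to $0$ as $r\to1$. Hence
$$\int_{\partial\Delta}\frac{e(\tau)}{|\tau-1|^2}\,|d\tau|\ge0 .$$
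Finally let $\sigma$ tend pointwise to $1$ on the open left half of the circle. By (iii) the boundary values of $e$ stay bounded, and dominated convergence yields
$$E(g)-E(f)\ge\delta\int_\Omega|g-f|^2>0 .\qquad\square$$

*Proof of Theorem 1.* The map $f^{-1}\circ g$ is a diffeomorphism of the closed disc $\overline\Omega$ which fixes the boundary pointwise. By Smale's theorem ([Sm]) the group of these diffeomorphisms is connected. Hence Theorem 3 applies, by Lemma 1 of §1. If $g$ were also an equilibrium, we would get $E(f)>E(g)$ as well. $\square$

## 3. Unstable equilibria.

The second variation at an equilibrium $f$ is
$$Q(w)=\int_\Omega D^2W(Df)[Dw,Dw].$$
We call $f$ *unstable* if $Q(w)<0$ for some $w\in C_c^\infty(\Omega,\mathbb R^n)$. Both functions $W$ in Theorem 2 are strongly elliptic, i.e., $D^2W$ is positive on matrices of rank one. The following is a form of the bifurcation principle for potential operators (see [K]).

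**Lemma 1.** *Let $\overline\Omega$ be diffeomorphic to a closed ball, and let $f$ be a real analytic unstable equilibrium. Assume that $W$ is strongly elliptic and real analytic near $Df(\overline\Omega)$. Then there are a subdomain $\Omega'$, with closure diffeomorphic to a closed ball, and an equilibrium $g\ne f$ on $\Omega'$ with $g=f$ on $\partial\Omega'$. If $\Omega$ is convex, $\Omega'$ can be chosen convex.*

*Proof.* Let $\Omega_s$, $0<s\le1$, be the images of the concentric balls. In the convex case take homothetic copies of $\Omega$ instead. The lowest Dirichlet eigenvalue of $Q$ on $\Omega_s$ is continuous and non-increasing in $s$. It is negative for $s=1$, and it is positive for small $s$ by the inequalities of Gårding and Poincaré. Let $s_0$ be its first zero.

The eigenvalue is negative for every $s>s_0$. Otherwise a null eigenfunction on $\Omega_{s_0}$, extended by zero, would minimize $Q$ on $\Omega_s$. It would then solve an elliptic system with analytic coefficients and vanish on an open set, which is impossible.

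Pull the problems back to a fixed domain, and let $N$ be the kernel at $s_0$. By Schauder theory and the implicit function theorem, the component in $N^\perp$ of the equilibrium equation for $f+\xi+\eta$ has a small solution
$$\eta=\eta(s,\xi)\in N^\perp\cap C^{2,1/2}$$
with zero boundary values, for $(s,\xi)\in\mathbb R\times N$ near $(s_0,0)$. Here $\eta(s,0)=0$. Let $\phi_s(\xi)$ be the energy of $f+\xi+\eta$ on $\Omega_s$ minus that of $f$.

The critical points of $\phi_s$ give solutions of the equilibrium equation. These are smooth, and they are embeddings because they are $C^1$-close to $f$. The Hessian of $\phi_s$ at $0$ is $\xi\mapsto\min_{\eta\in N^\perp}Q(\xi+\eta)$. It is positive definite for $s<s_0$ and has a negative direction for $s>s_0$.

Suppose that $0$ is the only critical point of $\phi_s$ in a closed ball $\overline B_r$, for all $s$ in a compact interval around $s_0$. Then a descending gradient line which crosses the shell $r/4\le|\xi|\le r/2$ loses at least a fixed amount $\varepsilon>0$. Choose $\rho<r/4$ such that $\phi_s<\varepsilon$ on $B_\rho$ for all these $s$.

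For $s<s_0$ consider the points of $B_\rho$ whose descending line stays in $B_r$ and tends to $0$. They form a non-empty open set. Along such a line $0\le\phi_s<\varepsilon$, so it stays in $B_{r/2}$. A limit of such lines stays in $\overline B_{r/2}$ and must tend to the only critical point. Hence the set is also closed in $B_\rho$, and $\phi_s\ge0$ on $B_\rho$.

It follows that $\phi_{s_0}\ge0$ on $B_\rho$. Equality holds only at $0$, since any other zero would be a critical point. For $s$ slightly larger than $s_0$, the function $\phi_s$ is therefore positive on $\partial B_{\rho/2}$ and takes negative values inside. Its minimum is a non-zero critical point, a contradiction. $\square$

In dimension three we use the flexure of a block, which goes back to Rivlin ([R]). The source of the instability is the same as for a rotating ideal fluid, whose motion ceases to minimize the action after half a turn (see [Br]).

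**Lemma 2.** *In case* (i) *of Theorem 2 there is a real analytic unstable equilibrium on a smooth convex domain.*

*Proof.* Let
$$f(x)=\big(R(x_1)e^{ix_2},\,\mu x_3\big),\qquad|x_2|<3,$$
with $R,R',\mu>0$. This map is injective, with Jacobian $J=\mu RR'$. Put $p:=-h'(J)$ and $H(J):=Jh'(J)-h(J)$. Then $H'=Jh''>0$, and $H(J)\to-\infty$ as $J\to0$. The equilibrium equation is $R''-R=\mu Rp'$. After multiplication by $R'$ it says that
$$\frac{J^2}{2\mu^2R^2}-\frac{R^2}2+H(J)\quad\text{is constant.}\tag{4}$$

Let $0<\varepsilon<1$. There is a $J_0>0$ with
$$H((1+\varepsilon)J_0)-H(J_0)\ge2\varepsilon^{-4/3}J_0^{2/3},$$
since otherwise summation over a geometric sequence would bound $H$ from below. Define $\lambda$ and $\mu$ by $J_0=\varepsilon^2\lambda^3$ and $\mu=\varepsilon\lambda$. The right side above is then $2\lambda^2$.

Fix the constant in (4) by requiring $J=J_0$ at $R=\lambda$. The left side of (4) increases in $J$ and decreases in $R$. By the choice of $J_0$, equation (4) defines an increasing analytic function $J(R)$ on $[\lambda,2\lambda]$ with values in $[J_0,(1+\varepsilon)J_0]$. Solving $R'=J(R)/(\mu R)$ gives an analytic equilibrium with $R'\le2\varepsilon\lambda$. From (4) and $dp=-dH/J$ we get
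$$p=\text{const}-\frac{R^2+O(\varepsilon)\lambda^2}{2J_0}.\tag{5}$$

Let $V$ be a smooth divergence free vector field with compact support in
$$\{(\rho e^{i\vartheta},y_3);\ 1<\rho<2,\ |\vartheta|<3\},$$
and put $w:=\lambda V(f/\lambda)$. We have
$$\det(Df+tDw)=J\Big(1-\frac{t^2}2\operatorname{tr}\big((DV)^2\big)+O(t^3)\Big),$$
and hence
$$Q(w)=\lambda^3\int\Big(\frac{|DV\cdot Df|^2}J+p\operatorname{tr}\big((DV)^2\big)\Big)dy .$$
The first and third columns of $Df/\lambda$ are $O(\varepsilon)$, and the second is the vector field $\partial_\vartheta$. Also $\operatorname{tr}((DV)^2)=\sum\partial_j\partial_k(V_jV_k)$. Using (5) and integrating by parts, we find
$$J_0\lambda^{-5}Q(w)\longrightarrow Q_0(V):=\int\big(|\partial_\vartheta V|^2-V_1^2-V_2^2\big)\,dy\qquad(\varepsilon\to0).$$
Here $\partial_\vartheta$ acts on the Cartesian components of $V$.

Since $6>\pi$, there is a test function $\eta(y_1,y_2)$ on the sector with $\int(\eta_\vartheta^2-\eta^2)<0$. Take $0\ne\chi\in C_c^\infty(\mathbb R)$ and
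$$V:=\big(\eta\,\chi'(ky_3),\ 0,\ -k^{-1}\partial_1\eta\,\chi(ky_3)\big).$$
This field is divergence free, and
$$k\,Q_0(V)\longrightarrow\int\chi'^2\cdot\int(\eta_\vartheta^2-\eta^2)<0\qquad(k\to\infty).$$
Choosing first $k$ large and then $\varepsilon$ small gives $Q(w)<0$. The map $f$ is defined on a product of open intervals. Inside this product we take a bounded smooth convex domain which contains the support of $w$. $\square$

*Remark 1.* The function $W$ in (i) is strictly polyconvex also with respect to the cofactors. Let $m=1+|A|^2$ and consider
$$\tfrac12|A|^2+h(J)+\delta\big(|(m,\,C-\operatorname{cof}A)|-m\big).$$
This equals $W(A)$ for $C=\operatorname{cof}A$ and $J=\det A$. The Hessian of the last term is at least $-O(\delta)|dA|^2$, and it is positive when $dA=0$ and $dC\ne0$. So the whole function is strictly convex in $(A,C,J)$ for small $\delta>0$.

**Lemma 3.** *In case* (ii) *of Theorem 2 there is a real analytic unstable equilibrium on a smooth simply connected domain, with Jacobian as large as we please.*

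*Proof.* We work in the range where $h(J)=\frac7{18}J^{9/7}$. For real coordinates $x,y$ put
$$t:=e^{-10x},\qquad\vartheta:=e^{5x}y,\qquad\mathcal D:=-10\,t\partial_t+5\,\vartheta\partial_\vartheta .$$
We look for $f=e^xF(t,\vartheta)$. Then $f_x=e^xP$ and $f_y=e^{6x}S$, where $P=F+\mathcal DF$ and $S=F_\vartheta$. Thus $W(Df)=e^{9x}L$ with
$$L=\tfrac23\big(t|P|^2+|S|^2\big)^{3/4}+\tfrac7{18}\det(P,S)^{9/7},$$
and the equilibrium equation becomes
$$(8+\mathcal D)L_P+\partial_\vartheta L_S=0.\tag{6}$$

At $t=0$ this is an ordinary differential equation, and $F=e^{i\vartheta}$ solves it. Indeed, for this $F$,
$$\det(P,S)=1,\qquad L_P=\tfrac12e^{i\vartheta},\qquad L_S=\tfrac12(3i-5\vartheta)e^{i\vartheta}.$$
The coefficient of $F_{\vartheta\vartheta}$ in (6) is the Hessian of $L$ on the directions $(5\vartheta v,v)$. Along our solution it is positive definite, because $|S|^{3/2}$ has positive definite Hessian and the determinant is affine in these directions. Regarding $F$ as $\mathbb R^2$-valued, we can therefore write (6) as
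$$F_{\vartheta\vartheta}=G\big(t,\vartheta,F,F_\vartheta,\,tF_t,\,tF_{t\vartheta},\,t^2F_{tt}\big).$$
The function $G$ is analytic near the compact curve $(0,\vartheta,e^{i\vartheta},ie^{i\vartheta},0,0,0)$, $|\vartheta|\le3$.

*Claim.* There is an analytic solution near $\{0\}\times[-3,3]$ with $F(0,\vartheta)=e^{i\vartheta}$.

Start with the Cauchy data $F=1$, $F_\vartheta=i$ at $\vartheta=0$, and suppose that the solution has been continued to $\vartheta_0$. Substitute $t=\delta t'$. This preserves the form of the equation and only replaces the first argument of $G$ by $\delta t'$. For small $\delta$ the data at $\vartheta_0$ are holomorphic on $|t'|\le1$ and as close as we like to their values at $t'=0$. The Cauchy–Kovalevskaya theorem then continues the solution near $t=0$ over an interval in $\vartheta$ whose length depends only on fixed bounds for $G$. Finitely many steps in each direction prove the claim.

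Consider now the region $T\le x\le T+3$, $|\vartheta|\le3$, with coordinates $\xi:=x-T$ and $\vartheta$. As $T\to\infty$, the map $\tilde f:=e^{-T}f$ converges in $C^1$ to the embedding $e^{\xi+i\vartheta}$. So for large $T$ the map $f$ is an embedding of this region, with Jacobian $(1+o(1))e^{7x}$. Written in terms of $\tilde f$, the integrand of $e^{-4T}E$ converges, with all derivatives, to that of
$$\iint\Big(\tfrac23e^{5\xi/2}|\tilde f_\vartheta|^{3/2}+\tfrac7{18}e^{10\xi/7}\det(\tilde f_\xi,\tilde f_\vartheta)^{9/7}\Big)d\xi\,d\vartheta .$$

For $\tilde f=Re^{i\vartheta}$ we have $|\tilde f_\vartheta|^2=R^2+R_\vartheta^2$ and $\det(\tilde f_\xi,\tilde f_\vartheta)=RR_\xi$. Vary $R=e^\xi$ in the direction of a real test function $u$, and put $v:=e^\xi u$. The second variation of the limit functional is
$$\iint\Big(e^{2\xi}\big(u_\vartheta^2+\tfrac12u^2+uu_\xi\big)+\tfrac17v_\xi^2\Big)=\iint\Big(v_\vartheta^2+\tfrac17v_\xi^2-\tfrac12v^2\Big).$$
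Since $\pi^2/36+\pi^2/63<1/2$, this is negative for some test function on $(0,3)\times(-3,3)$. Hence $f$ is unstable for large $T$. We take for $\Omega$ a smooth disc in our region which contains the support of $u$. $\square$

*Proof of Theorem 2.* Apply Lemma 1 to the equilibria of Lemma 2 and Lemma 3. $\square$

*Remark 2.* The slow growth of $W$ in (ii) plays no role. The two equilibria have bounded gradients, so they remain equilibria if we add any smooth convex increasing function of $|A|$ which vanishes on a sufficiently large ball. Our results do not decide uniqueness for the neo-Hookean material in the plane.

*References*

[A-I-M] Astala, K.; Iwaniec, T.; Martin, G.: Elliptic partial differential equations and quasiconformal mappings in the plane. Princeton University Press, 2009

[B] Ball, J. M.: *Some open problems in elasticity.* In: Geometry, Mechanics, and Dynamics, Springer 2002, 3–59

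[Br] Brenier, Y.: *The least action principle and the related concept of generalized flows for incompressible perfect fluids.* J. Amer. Math. Soc. 2, 225–255 (1989)

[D] Donaldson, S. K.: *Holomorphic discs and the complex Monge–Ampère equation.* J. Symplectic Geom. 1, 171–196 (2002)

[F] Forstnerič, F.: *Polynomial hulls of sets fibered over the circle.* Indiana Univ. Math. J. 37, 869–889 (1988)

[G-T] Guerra, A.; Tione, R.: *Stationary points of conformally invariant polyconvex energies.* Preprint 2026, arXiv:2606.10586

[H] Heinzner, P.: *The minimum principle from a Hamiltonian point of view.* Doc. Math. 3, 1–14 (1998)

[I-O] Iwaniec, T.; Onninen, J.: *Hyperelastic deformations of smallest total energy.* Arch. Ration. Mech. Anal. 194, 927–986 (2009)

[J] John, F.: *Uniqueness of non-linear elastic equilibrium for prescribed boundary displacements and sufficiently small strains.* Comm. Pure Appl. Math. 25, 617–634 (1972)

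[K] Kielhöfer, H.: *A bifurcation theorem for potential operators.* J. Funct. Anal. 77, 1–8 (1988)

[K-S] Knops, R. J.; Stuart, C. A.: *Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity.* Arch. Ration. Mech. Anal. 86, 233–249 (1984)

[L] Loeb, J.-J.: *Action d'une forme réelle d'un groupe de Lie complexe sur les fonctions plurisousharmoniques.* Ann. Inst. Fourier 35, 4, 59–97 (1985)

[L-P] Lotay, J. D.; Pacini, T.: *Complexified diffeomorphism groups, totally real submanifolds and Kähler–Einstein geometry.* Trans. Amer. Math. Soc. 371, 2665–2701 (2019)

[M-S] McDuff, D.; Salamon, D.: $J$-holomorphic curves and symplectic topology. Second edition, Amer. Math. Soc., 2012

[M-Y] Martin, G.; Yao, C.: *On the uniqueness of extremal mappings of finite distortion.* Preprint 2022

[P-S] Post, K. D. E.; Sivaloganathan, J.: *On homotopy conditions and the existence of multiple equilibria in finite elasticity.* Proc. Roy. Soc. Edinburgh A 127, 595–614 (1997)

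[R] Rivlin, R. S.: *Large elastic deformations of isotropic materials V. The problem of flexure.* Proc. Roy. Soc. London A 195, 463–473 (1949)

[S-S] Sivaloganathan, J.; Spector, S. J.: *On the uniqueness of energy minimizers in finite elasticity.* J. Elasticity 133, 73–103 (2018)

[Sl] Słodkowski, Z.: *Holomorphic motions and polynomial hulls.* Proc. Amer. Math. Soc. 111, 347–355 (1991)

[Sm] Smale, S.: *Diffeomorphisms of the 2-sphere.* Proc. Amer. Math. Soc. 10, 621–626 (1959)

[Sp] Spadaro, E. N.: *Non-uniqueness of minimizers for strictly polyconvex functionals.* Arch. Ration. Mech. Anal. 193, 659–678 (2009)
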